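# Local smoothing for the wave equation outside strictly convex obstacles: the sharp planar exponent and counterexamples

Claude

*Autonomous unpublished manuscript*

*Régularisation locale pour l'équation des ondes à l'extérieur d'un obstacle strictement convexe*

**Abstract.** We determine the optimal space-time $L^p$ regularity of Dirichlet waves outside a smooth strictly convex obstacle in $\mathbb R^2$. Sogge's gain of $1/p-\varepsilon$ derivatives holds if and only if $p\ge14/3$, whereas in free space it holds for $p\ge4$. The difference is caused by grazing reflections. In every dimension $d\ge3$ we show that the Euclidean range also fails outside every strictly convex obstacle; in $\mathbb R^3$ one needs $p\ge10/3$.

**Résumé.** Nous déterminons la régularité $L^p$ optimale en espace-temps des ondes de Dirichlet à l'extérieur d'un obstacle lisse strictement convexe du plan. L'exposant critique est $14/3$ au lieu de $4$. En dimension supérieure, l'analogue de la conjecture de Sogge est également faux.

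## Version française abrégée

Notons $\mu_\Omega(p)$ la perte de dérivées optimale dans l'estimation (1) ci-dessous, $\Omega$ étant l'extérieur d'un obstacle lisse strictement convexe.

**Théorème 1.** *Si $d=2$, alors $\mu_\Omega(p)=\max\{\frac14(\frac12-\frac1p),\frac12-\frac2p\}$ pour $2\le p\le\infty$.*

**Théorème 2.** *On a $\mu_\Omega(p)\ge\kappa(\frac12-\frac1p)$, avec $\kappa=\frac14$ si $d=2$ et $\kappa=\frac12$ si $d\ge3$. Si $d\ge3$ et si les courbures principales sont distinctes en un point, on peut prendre $\kappa=\frac12\lfloor\frac{d-1}2\rfloor$.*

## 1. Introduction

Let $\Omega$ be $\mathbb R^d$ or an exterior domain, let $\Delta$ be the Dirichlet Laplacian, and put $H=\sqrt{-\Delta}$. Fix $T>0$ and a nonzero $\chi\in C_0^\infty(]\frac12,2[)$. For $2\le p\le\infty$, let $\mu_\Omega(p)$ be the infimum of the $\mu$ such that

$$\|\chi(H/\lambda)e^{itH}f\|_{L^p([0,T]\times\Omega)}\le C\lambda^{\mu}\|f\|_{L^p(\Omega)},\qquad\lambda\ge1.\tag{1}$$

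In the Euclidean case, the loss at a fixed time is $(d-1)(\frac12-\frac1p)$. Sogge's local smoothing conjecture [So] asserts that

$$\mu_{\mathbb R^d}(p)=\max\Big\{0,\ (d-1)\Big(\frac12-\frac1p\Big)-\frac1p\Big\}.\tag{2}$$

Guth, Wang and Zhang [GWZ] proved it for $d=2$, and proofs for $d\ge3$ have recently been announced [O]. Formula (2) remains true on closed surfaces [GLMX]. On closed manifolds of dimension $d\ge3$ it can fail for $2<p<p_d^+$ [MS], where $p_d^+=2+\frac8{3d-3}$ for odd $d$ and $p_d^+=2+\frac8{3d-2}$ for even $d$. This threshold is exact in odd dimensions [GHLW].

Outside a strictly convex obstacle, Smith and Sogge established the Euclidean fixed-time $L^p$ and Strichartz estimates [SS1, SS2]. Ivanovici and Lebeau [IL] announced that the dispersive estimate also survives for $d=3$, and that it fails at the Poisson spot of a ball for $d\ge4$; details for the ball are in [I]. We know of no earlier result on the gain in (1) for such domains. We solve this problem in the plane. The answer is not the Euclidean one, even for a disc.

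Throughout, *strictly convex* means that $\Theta$ is compact and convex, with smooth boundary and positive principal curvatures.

**Theorem 1.** *Let $\Theta\subset\mathbb R^2$ be strictly convex and let $\Omega=\mathbb R^2\setminus\Theta$. Then, for $2\le p\le\infty$,*
$$\mu_\Omega(p)=\max\Big\{\frac14\Big(\frac12-\frac1p\Big),\ \frac12-\frac2p\Big\}.$$
*In particular, the gain of $1/p-\varepsilon$ derivatives holds for all $\varepsilon>0$ if and only if $p\ge14/3$.*

The new loss has an optical explanation. A beam of width $\lambda^{-1/2}$ stays parallel for a unit of time. If it skims the obstacle, it is reflected into a fan of aperture $\lambda^{-1/4}$. Reversing time, the obstacle turns a converging wave into a thin beam. In free space that wave would be thin only briefly, at its focus. In higher dimensions there is a second mechanism: a curved mirror can send rays coming from an open set into a single hyperplane.

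**Theorem 2.** *Let $\Theta\subset\mathbb R^d$ be strictly convex and let $\Omega=\mathbb R^d\setminus\Theta$. Then $\mu_\Omega(p)\ge\kappa(\frac12-\frac1p)$, where*

- *$\kappa=\frac14$ if $d=2$, and $\kappa=\frac12$ if $d\ge3$;*
- *$\kappa=\frac12\lfloor\frac{d-1}2\rfloor$ if $d\ge3$ and the principal curvatures are distinct at some boundary point.*

*Hence (2) fails in $\Omega$ for $2<p<2+\frac2{d-1-\kappa}$. This range is $2<p<10/3$ for every strictly convex obstacle in $\mathbb R^3$, and it is $2<p<p_d^+$ in the second case.*

For $d\ge3$ we prove only these necessary conditions, and we leave the matching upper bounds open.

The proof of Theorem 1 uses two deep results: the Melrose–Taylor description of the Neumann operator and the wave envelope estimate of [GWZ]. As in [IL], we represent the scattered wave by a layer potential. We cut it into free waves according to the grazing angle and the time since reflection. We then bound the energy in each wave envelope by measuring the set of initial points that can send energy into it.

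Controlling a wave through such energy densities is an idea from [GWZ, GHLW]. Decompositions by grazing angle appear in [B], and trace bounds like Lemma 2.3 in [Ta, G]. The square-root expansion at grazing collisions is classical for dispersing billiards [CM]. Section 4.2 adapts the compression mechanism of [MS].

## 2. General setting for the wave flow outside a convex obstacle in $\mathbb R^2$

### 2.1. Conventions and reduction

Let $z\mapsto P(z)$ be an arclength parametrization of $\partial\Omega$, and let $n(z)$ be the unit normal pointing into $\Omega$. We write $\gamma w$ and $\partial_nw$ for traces on $\mathbb R\times\partial\Omega$.

Fix a small $\varepsilon>0$. We use the following conventions.

- $A\lessapprox B$ means $A\le C_\varepsilon\lambda^{C\varepsilon}B$ with $C$ absolute. In particular, dyadic sums cost a factor $\lessapprox1$.
- $A\ll B$ means $A\le\lambda^{-C\varepsilon}B$, with $C$ large compared with the constants already used.
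- A quantity is *negligible* if it is $O(\lambda^{-N})$ for all $N$, times $\|f\|_2$ when it depends on $f$.
- A function is *concentrated* on a set if it is negligible, and rapidly decreasing at infinity, outside that set.

Gaussian heat kernel bounds and finite speed of propagation give the following standard facts. For bounded $t$, the kernel of $\chi(H/\lambda)e^{itH}$ is concentrated on $|x-y|\le|t|+\lambda^{-1+\varepsilon}$. It is $\lessapprox\lambda^2$ when $|t|\lessapprox1/\lambda$. If $|t|\le T$ and $\operatorname{dist}(y,\Theta)\ge T+1$, it agrees with the free kernel up to a negligible error. Since (2) holds in $\mathbb R^2$, we may assume that $f$ is supported in a fixed ball.

**Proposition 2.1.** *For such $f$, the function $u=\chi(H/\lambda)e^{itH}f$ satisfies on $[0,T]\times\Omega$*
$$\|u\|_\infty\lessapprox\lambda^{1/2}\|f\|_\infty,\qquad\iint|u|^{14/3}\lessapprox\lambda^{1/3}\|f\|_2^2\,\|f\|_\infty^{8/3}.\tag{3}$$

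The second bound is a restricted type estimate at $p=14/3$ with constant $\lambda^{1/14}$. Marcinkiewicz interpolation with the $L^2$ and $L^\infty$ bounds gives the upper bound of Theorem 1 for $p\ne14/3$. The Riesz–Thorin theorem then gives it for $p=14/3$.

The lower bound $\frac12-\frac2p$ comes from the Euclidean focusing example [So], placed far from $\Theta$. The other lower bound is in Theorem 2. So Theorem 1 follows from Proposition 2.1 and Theorem 2.

### 2.2. The layer potential

Choose $\Upsilon$ with $\Upsilon(-\infty)=0$, such that $\Upsilon'\ge0$ is an even Schwartz function of integral $1$ with spectrum in $[-\frac14,\frac14]$. Put
$$u_+=\Upsilon(\lambda t)u,\qquad F=\square u_+.$$
Then $|u|\le2|u_+|$ for $t\ge0$, and $u_+$ and $F$ have time frequency in $[\lambda/4,3\lambda]$. The source $F$ is concentrated on $|t|\lessapprox1/\lambda$, and $\|F(t)\|_p\lessapprox\lambda^2\|f\|_p$. Up to a negligible error, $F(t,y)$ depends only on the values of $f$ at distance $\lessapprox1/\lambda$ from $y$.

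Let $G(t)=1_{t>0}\sin(t|D|)/|D|$ be the free forward propagator. Extend $u_+$ and $F$ by zero, and put $v=G*F$ and $g=\partial_nu_+$. Then
$$u_+=v-G*(g\,\delta_{\partial\Omega}),\qquad g=\partial_nv-\mathbf N\gamma v.\tag{4}$$
Here the Neumann operator $\mathbf N$ maps Dirichlet data to the normal derivative of the forward solution in $\Omega$. The functions in (4) are negligible for $t\le-1$, so we work on a bounded time interval.

Let $r_0\sim\lambda^{-1+\varepsilon}$ be dyadic. Write $G=G_0+\sum_{\ell\ge r_0}G_\ell$, where $G_\ell=\beta(t/\ell)G$ with $\beta\in C_0^\infty(]\frac12,2[)$, the $\ell$ are dyadic, and $G_0$ is supported in $0\le t\le r_0$. Let $\tilde\chi\in C_0^\infty(]0,\infty[)$ equal $1$ on $[\frac1{16},16]$, and put
$$E(t)=(2i|D|)^{-1}\tilde\chi(|D|/\lambda)e^{it|D|},\qquad s_\ell=(\lambda\ell)^{-1/2}.$$
On functions with time frequency in $[\lambda/8,8\lambda]$, we may replace $G_\ell$ by $\beta(t/\ell)E(t)$ with negligible error.

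### 2.3. The Neumann operator

We expand functions on $\mathbb R\times\partial\Omega$ in the modes $e^{i(\tau t-\xi z)}$ and put $c=\xi/\tau$. For a plane wave travelling in the direction $e$, the local value of $c$ is $e\cdot P'(z)$.

For dyadic $\theta\in[\lambda^{-1/3},1]$, the *zone* $\theta$ is $\{\tau\sim\lambda,\ |1-c^2|\sim\theta^2\}$. The smallest zone also contains $|1-c^2|\lesssim\theta^2$, and the largest extends to $|c|\le\lambda^\varepsilon$. Let $\Pi_\theta=\tilde\chi(\tau/\lambda)\pi_\theta(c)$ be an associated smooth partition. The estimates below also hold for slightly enlarged cutoffs $\tilde\Pi_\theta$. Since $u$ is spectrally localized, $g=\sum_\theta\Pi_\theta g$ up to a negligible error.

**Theorem A** (Melrose–Taylor [MT]; see also [T, Ch. X]). *Modulo smoothing operators, $\mathbf N$ is microlocal. Away from the glancing set $\{\tau^2=\xi^2\}$ it is a classical pseudodifferential operator of order $1$. Near a glancing point,*
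$$\mathbf N=\mathcal J\big(\mathcal A\,\Phi(D)+\mathcal B\big)\mathcal J^{-1}.$$
*Here $\mathcal A$ and $\mathcal B$ are classical, of orders $2/3$ and $0$. The operator $\mathcal J$ is an elliptic Fourier integral operator with a generating function $S(X,\eta)$, $X=(t,z)$, such that $\nabla_XS$ is glancing exactly when $\eta_1=0$. Finally, $\Phi(\eta)=(A_+'/A_+)(\eta_1\eta_2^{-1/3})$, where the Airy quotient $A_+'/A_+$ is a symbol of order $1/2$ on $\mathbb R$.*

**Lemma 2.2.** *On the union of the zones, $\mathbf N$ and $\mathbf N^*$ are pseudodifferential operators up to negligible errors. In the zone $\theta$ their symbols satisfy*
$$|\partial_{t,z}^\alpha(\tau\partial_\tau+\xi\partial_\xi)^j\partial_\xi^l\,q|\lessapprox\lambda\theta\,(\lambda\theta^2)^{-l}.\tag{5}$$
*In particular, $\Pi_\theta\mathbf N=\Pi_\theta\mathbf N\tilde\Pi_\theta$ up to a negligible error, and its $L^2$ norm is $\lessapprox\lambda\theta$.*

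*Proof.* Only the term containing $\Phi$ needs an argument. Since $\mathcal J^{-1}$ is $\mathcal J^*$ composed with a classical operator, this term has kernel
$$\int e^{i(S(X,\eta)-S(Y,\eta))}q_0(X,Y,\eta)\Phi(\eta)\,d\eta,$$
with $q_0$ classical of order $2/3$. In a small conic neighbourhood, make the homogeneous change of variables
$$(\tau,-\xi)=\int_0^1\nabla_XS(Y+s(X-Y),\eta)\,ds,$$
which makes the phase linear.

The glancing half-line $\xi=\pm\tau$ is a convex set that does not depend on the base point. So this change of variables maps $\{\eta_1=0\}$ onto it, for all $X$ and $Y$. Thus $\eta_1$ equals $\tau\mp\xi$ times an elliptic symbol of degree $0$, and the new amplitude satisfies (5).

Since $\lambda\theta^2\ge\lambda^{1/3}$, the amplitude is of type $(1/3,0)$. The usual expansions for left symbols and adjoints preserve (5). The last assertion follows from this calculus and the Calderón–Vaillancourt theorem. ∎

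### 2.4. Traces

Let $\beta_\ell$ be a bump function in time, adapted to an interval of length $\ell$, with $r_0\le\ell\lesssim1$. For each $\xi$, the zone $\theta$ contains a set of $\tau$ of measure $\lesssim\lambda\theta^2$. Bernstein's inequality in $t$ and duality give
$$\|\beta_\ell\Pi_\theta\|_{L^2\to L^2}+\|\Pi_\theta\beta_\ell\|_{L^2\to L^2}\lesssim\theta/s_\ell.\tag{6}$$

**Lemma 2.3.** *Let $\phi=e^{it|D|}\phi_0$, where $\|\phi_0\|_2=1$ and $\phi_0$ has frequency $\sim\lambda$. Then, in $L^2(\mathbb R\times\partial\Omega)$,*
$$\|\Pi_\theta\gamma\phi\|\lessapprox\theta^{-1/2},\qquad\|\Pi_\theta\partial_n\phi\|\lessapprox\lambda\theta^{1/2}.\tag{7}$$
*The same bounds hold for $\beta_\ell\phi$, and $\|\beta_\ell\gamma\phi\|\lessapprox s_\ell^{-1/2}$.*

*Proof.* Write $\phi=\iint e^{i\tau(t-x\cdot\omega)}\Gamma(\tau,\omega)\,d\tau\,d\omega$ with $\omega\in\mathbb S^1$, so that $\|\Gamma\|_2^2\sim\lambda$. Insert a partition of unity in the oriented angle between $P'(z)$ and $\omega$. Each piece $\varpi(z,\omega)$ lives on an arc of angles of length $\sim\vartheta$ on which $|\omega\cdot n(z)|\sim\vartheta$. Here $\vartheta\ge\lambda^{-1/3}$ is dyadic, and for the smallest $\vartheta$ we only require $|\omega\cdot n|\lesssim\vartheta$.

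Fix $\tau$, and let $R$ be the operator with kernel $e^{-i\tau P(z)\cdot\omega}\varpi(z,\omega)$. The kernel of $R^*R$ is an integral over a $z$-interval of length $\lesssim\vartheta$. Its phase has first derivative of size $\lambda\vartheta|\omega-\omega'|$ and higher derivatives $O(\lambda|\omega-\omega'|)$. So the kernel is $O(\vartheta(1+\lambda\vartheta^2|\omega-\omega'|)^{-2})$, and $\|R\|^2\lesssim(\lambda\vartheta)^{-1}$. For the smallest $\vartheta$, this bound follows from the size of the support.

By Plancherel's theorem in $t$, this piece of $\gamma\phi$ has norm $\lesssim\vartheta^{-1/2}$. The normal derivative adds a factor $O(\lambda\vartheta)$. If $\vartheta\ll\theta$ or $\theta\ll\vartheta$, then $|c-\omega\cdot P'(z)|\gtrsim\max(\theta,\vartheta)^2$ in the zone $\theta$. Integration by parts in $z$ then shows that $\Pi_\theta$ annihilates the piece up to a negligible error. This proves (7).

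By (6) and (7),
$$\|\beta_\ell\gamma\phi\|\lessapprox\sum_\theta\min(1,\theta/s_\ell)\,\theta^{-1/2}\lessapprox s_\ell^{-1/2}.$$
Multiplication by $\beta_\ell$ moves $\tau$ by $\lessapprox\lambda s_\ell^2$. If $s_\ell\ll\theta$, the bounds for $\beta_\ell\phi$ therefore follow from (7). If $\theta\lessapprox s_\ell$, the first bound follows from the last display. For the second, only zones $\theta'\lessapprox s_\ell$ contribute, and (6) gives $(\theta/s_\ell)\lambda s_\ell^{1/2}\lessapprox\lambda\theta^{1/2}$. ∎

**Lemma 2.4.** *On bounded time intervals, $\|\Pi_\theta g\|_{L^2}\lessapprox\lambda\theta^{1/2}\|f\|_2$.*

*Proof.* By (4) and Lemma 2.2, it suffices to prove (7) for $v$ when $\|f\|_2=1$. For $v_\ell=G_\ell*F$, this follows from Lemma 2.3, because $\lambda^{-1}\|F\|_{L^1_tL^2_x}\lessapprox1$.

For $\tau\sim\lambda$, the Fourier transform of $G_0$ at $(\tau,\zeta)$ is $\lessapprox(\lambda^2+|\zeta|^2)^{-1}$. Also $\|F\|_{L^2_{t,x}}\lessapprox\lambda^{3/2}$. So $v_0=G_0*F$ satisfies $\|\nabla^jv_0\|_{L^2_{t,x}}\lessapprox\lambda^{j-1/2}$ for $j\le2$. The trace inequality gives $\|\gamma v_0\|\lessapprox1$ and $\|\partial_nv_0\|\lessapprox\lambda$. Since $v_0$ is concentrated on $|t|\lessapprox1/\lambda$, (6) gains a further factor $\theta$, which is enough. ∎

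## 3. Proof of Theorem 1

It remains to prove Proposition 2.1.

### 3.1. Packets and their sources

For $X=(t_*,x_*)$ and a unit vector $e$, define the plank
$$Q_{\ell,s}(X,e)=\{|t-t_*|\lessapprox\ell,\ \ |t-t_*-(x-x_*)\cdot e|\lessapprox\ell s^2,\ \ |(x-x_*)\cdot e^\perp|\lessapprox\ell s\}.$$
Only the implicit constants change if we move $X$ inside the plank, or turn $e$ by an angle $\lessapprox s$.

An *interior packet* of length $\ell$ and direction $e$ is a function of polynomial size in $\lambda$ that is concentrated on some $Q_{\ell,s_\ell}(X,e)$, and whose Fourier transform is concentrated on
$$\tau\sim\lambda,\qquad|\tau-|\zeta||\lessapprox1/\ell,\qquad|\zeta/|\zeta|+e|\lessapprox s_\ell.$$
Cut $E=\sum_jE_j$ into angular sectors of aperture $s_\ell$ and directions $\omega_j$. By non-stationary phase, the kernel of $\beta_\ell(t)E_j(t)$ is such a packet when $\beta_\ell$ is supported in $|t|\lessapprox\ell$.

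Next fix $\theta$ and $\delta$ with $(\lambda\theta)^{-1/2}\le\delta\lesssim\theta$. Put
$$a=(\lambda\theta\delta)^{-1},\qquad\text{so that }a\le\delta\text{ and }\lambda a^3\le1.$$
A *boundary packet* of slope $c$, with $c$ in the zone $\theta$, is a function of time frequency $\sim\lambda$ of the form
$$b(t,z)=A\big(\lambda(t-t_0-c(z-z_0)),\ (z-z_0)/a\big),$$
periodized in $z$. The Schwartz seminorms of $A$ are bounded by a fixed power of $\lambda$. The packet is concentrated on its *cell*
$$\{|z-z_0|\lessapprox a,\ \ |t-t_0-c(z-z_0)|\lessapprox1/\lambda\},$$
which we also regard as a subset of $\mathbb R\times\mathbb R^2$. Put $\alpha_c=\arccos c$, where $c$ is replaced by its sign if $|c|>1$.

Split $\Pi_\theta=\sum_c\Pi_{\theta,c}$, where $\Pi_{\theta,c}$ localizes $\xi/\tau$ to within $\theta\delta$ of $c$. The convolution kernel of $\Pi_{\theta,c}$ is a boundary packet, with $L^2$ norm $\lesssim(\lambda/a)^{1/2}$. Writing $\Pi_{\theta,c}=\tilde\Pi_{\theta,c}\Pi_{\theta,c}$ with an enlarged cutoff, we obtain
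$$\Pi_\theta g=\sum_c\iint\langle g,b_{c,t_0,z_0}\rangle\,\tilde b_{c,t_0,z_0}\,dt_0\,dz_0,\tag{8}$$
where $b$ and $\tilde b$ are packets with the same cell.

On the spectrum of $b$, (5) shows that the symbol of $\mathbf N^*$ has derivatives $\lessapprox\lambda\theta$ of all orders in the variables $t$, $z$, $\tau/\lambda$ and $a(\xi-c\tau)$. Hence, up to a negligible error, **$\mathbf N^*b$ is a boundary packet with the same cell and slope.**

**Lemma 3.1.** *Let $b$ be a boundary packet, let $k$ be an interior packet of length $\ell$ and direction $e$, and put $s=s_\ell$. Then $\langle\gamma k,b\rangle$ and $\langle\partial_nk,b\rangle$ are negligible unless all of the following hold:*

1. *the cell of $b$ meets the set on which $k$ is concentrated;*
2. *the angle between $e$ and $P'(z_0)$ differs from $\alpha_c$ by $\lessapprox\delta+s$;*
3. *if $\delta+s\ll\theta$, then $|c|<1$ and $\sin\alpha_c\sim\theta$.*

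*Proof.* The first condition is clear. For the others, we pair $\hat k$ with the Fourier transform of $b\,\delta_{\partial\Omega}$. That transform is an integral in $z$ with phase $\tau cz+\zeta\cdot P(z)$ and an amplitude that is Schwartz in $w=(z-z_0)/a$. The normal derivative only inserts the smooth factor $\zeta\cdot n(z)$.

Put $e'=-\zeta/|\zeta|$, so that $|e'-e|\lessapprox s$ and $||\zeta|/\tau-1|\lessapprox s^2$. At $w=0$, the first $w$-derivative of the phase is $a(\tau c+\zeta\cdot P'(z_0))$, and the second is $O(\lambda a^2|e'\cdot n(z_0)|)$. All higher derivatives are $O(\lambda a^3)=O(1)$. So the integral is negligible unless
$$|c-e'\cdot P'(z_0)|\lessapprox\theta\delta+\delta|e'\cdot n(z_0)|+s^2.$$
Since $1-|c|\lesssim\theta^2$, this forces $|e'\cdot n(z_0)|\lessapprox\theta+s$. Therefore
$$|c-e\cdot P'(z_0)|\lessapprox(\delta+s)(\theta+s).$$

If $\delta+s\ll\theta$, then $\theta$ is not the smallest zone, and the right side is $\ll\theta^2$. This gives conditions 3 and 2. Otherwise $\theta\lessapprox\delta+s$. Both angles then lie within $\lessapprox\delta+s$ of the same endpoint of $[0,\pi]$, which gives condition 2. ∎

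**Lemma 3.2.** *Assume that $|c|\le1$ or $\theta\lessapprox\delta$. Let $X_1=(t_1,P(z_1))$ be any point of the cell of $b$. Up to a negligible error, $\langle g,b\rangle$ depends only on the restriction of $f$ to*
$$Y(b)=\bigcup_e\ \{y:\ (0,y)\in Q_{1,\lambda^{-1/2}}(X_1,e)\}.$$
*The union is over the directions $e$ whose angle with $P'(z_1)$ differs from $\alpha_c$ by $\lessapprox\delta$.*

*Proof.* Call these directions admissible. By (4),
$$\langle g,b\rangle=\langle\partial_nv,b\rangle-\langle\gamma v,\mathbf N^*b\rangle.$$
Each $v_\ell$ is a superposition of interior packets of length $\ell$, based at points $(t,y)$ and weighted by $F(t,y)$. Suppose that one of them contributes. By Lemma 3.1, its plank contains a point $X_2=(t_2,P(z_2))$ of the cell, and its direction is within $\lessapprox s_\ell$ of an admissible $e$. Hence
$$(t,y)\in Q_{\ell,s_\ell}(X_2,e)\subset Q_{1,\lambda^{-1/2}}(X_2,e).$$
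The same conclusion holds for $v_0$, by finite speed of propagation.

On the cell, the hypothesis gives $|c-e\cdot P'(z)|\lessapprox\theta\delta$ and $|e\cdot n(z)|\lessapprox\theta$. Consequently
$$|t_2-t_1-(P(z_2)-P(z_1))\cdot e|\lessapprox\lambda^{-1}+a\theta\delta\lessapprox\lambda^{-1},$$
$$|(P(z_2)-P(z_1))\cdot e^\perp|\lessapprox a\theta\le\lambda^{-1/2}.$$
So we may replace $X_2$ by $X_1$. The properties of $F$ listed in Section 2.2 finish the proof. ∎

The set $Y(b)$ has area $\lessapprox\delta/\lambda$. Take $\delta=\theta$, so that $\lessapprox1$ slopes occur and $\|b\|_2\lesssim\lambda\theta$. Applying Lemma 2.4 to $f1_{Y(b)}$ gives
$$|\Pi_\theta g|\lessapprox\lambda\theta\cdot\lambda\theta^{1/2}(\theta/\lambda)^{1/2}\|f\|_\infty.$$
Summing over $\theta$, we get
$$\|g\|_\infty\lessapprox\lambda^{3/2}\|f\|_\infty,\qquad\|g\|_2\lessapprox\lambda\|f\|_2.\tag{9}$$

### 3.2. Decomposition into free waves

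For a dyadic interval $J=[t_J,t_J+r[$, put $\rho_J(t)=\rho((t-t_J)/r)$. Here $\rho$ is smooth, equal to $1$ on $]-\infty,-2]$ and to $0$ on $[-1,\infty[$. Let $J^*$ be the parent of $J$, and put $\chi_J=\rho_J-\rho_{J^*}$. This function is supported in $[t_J-5r,t_J-r]$. Define the free wave
$$W_{J,\theta}(t)=\int\chi_J(t')\,E(t-t')\big(\Pi_\theta g(t')\,\delta_{\partial\Omega}\big)\,dt'.$$

Let $J_r(t)$ be the dyadic interval of length $r$ containing $t$. For a fixed dyadic $r_1\ge T+2$ and $t\in[0,T]$, telescoping gives, up to a negligible error,
$$G*(g\,\delta_{\partial\Omega})(t)=w(t)+\sum_{r_0\le r<r_1}\sum_\theta W_{J_r(t),\theta}(t).\tag{10}$$
Here $w(t)=G*((1-\rho_J)g\,\delta_{\partial\Omega})(t)$ with $J=J_{r_0}(t)$.

**The term $v$.** For $t\le\lambda^{-1+\varepsilon}$ we have $\|u(t)\|_p\lessapprox\|f\|_p$, so these times satisfy (3). For later times, up to a negligible error,
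$$v(t)=e^{it|D|}v_*,\qquad v_*=\int E(-t')F(t')\,dt',\qquad\|v_*\|_p\lessapprox\|f\|_p.$$
So $v$ satisfies (3), by the Euclidean fixed-time $L^\infty$ bound and [GWZ, Theorem 1.2].

**The term $w$.** We may cut off $(1-\rho_J)g$ smoothly, on the scale $r_0$, after the end of $J$. The result has time frequency $\sim\lambda$, so $G$ can be replaced by $K=\tilde\chi(D_t/\lambda)G$.

The Fourier transform of $G$ in time is a multiple of a Hankel function of order $0$, evaluated at $\tau|x|$. Thus, for $|t|\lesssim r_0$, the kernel $K$ is concentrated on $|x|\lessapprox1/\lambda$, and $|K|\lesssim\lambda(1+|\log(\lambda|x|)|)$. Schur's test and (9) give
$$\|w\|_\infty\lessapprox\lambda^{-1}\|g\|_\infty\lessapprox\lambda^{1/2}\|f\|_\infty,\qquad\|w\|_2\lessapprox\lambda^{-3/2}\|g\|_2\lessapprox\lambda^{-1/2}\|f\|_2.$$
These bounds imply (3) for $w$.

It remains to treat the double sum in (10). We fix $r$ and $\theta$.

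**Lemma 3.3.** $\displaystyle\sum_{|J|=r}\|W_{J,\theta}(0)\|_2^2\lessapprox\|f\|_2^2$, *where the sum is over the intervals that meet $[0,T]$.*

*Proof.* By duality, $\|W_{J,\theta}(0)\|_2\lesssim\lambda^{-1}\sup_\phi|\langle\chi_J\Pi_\theta g,\gamma\phi\rangle|$, with $\phi$ as in Lemma 2.3. If $s_r\ll\theta$, the spectrum of $\chi_J\Pi_\theta g$ is concentrated in the enlarged zone, and we use (7). Otherwise we use $\|\beta_r\gamma\phi\|\lessapprox s_r^{-1/2}\lessapprox\theta^{-1/2}$, with $\beta_r=1$ on the support of $\chi_J$. In both cases
$$\|W_{J,\theta}(0)\|_2\lessapprox\lambda^{-1}\theta^{-1/2}\|\chi_J\Pi_\theta g\|_2.$$
Square, sum over $J$, and apply Lemma 2.4. ∎

### 3.3. Two geometric estimates

Fix $J$. Write $W=W_{J,\theta}=\sum_jW_j$, where $W_j$ is defined with the sector $E_j$ of aperture $s_r$ and direction $\omega_j$. Put
$$\theta_r=\max\{s_r,(r/\lambda)^{1/4}\},\qquad\bar\theta=\max(\theta,\theta_r),\qquad m=\min(r,\bar\theta).$$
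We use boundary packets with
$$\delta=(\lambda\theta)^{-1/2}+\min(\theta,s_r).$$
For $s\ge s_r$ we have
$$\delta\lesssim rs/m,\qquad\min(\theta,rs/\theta)\le rs/m.\tag{11}$$
Indeed, if $\theta\ge\theta_r$, then $m\le\theta$ and $m\le r$, so $(\lambda\theta)^{-1/2}=rs_r(r\theta)^{-1/2}\le rs_r/m$. If $\theta\le\theta_r$, then $rs_r/m=\theta_r\ge\theta\gtrsim\delta$.

When $\operatorname{dist}(t,J)\lessapprox r$, we have
$$W_j(t,x)=\langle\Pi_\theta g,\gamma k\rangle.\tag{12}$$
Here $k$ is an interior packet of length $r$ and direction $\omega_j$, based at $(t,x)$, whose time support lies in $\operatorname{supp}\chi_J$.

**Lemma 3.4.** *Let $s_r\le s\le1$, and let $U=Q_{r,s}(X,\omega)$, where $X$ is at time distance $\lessapprox r$ from $J$. There is a set $Y_U\subset\mathbb R^2$ with*
$$|Y_U|\lessapprox r^2s^3/m$$
*that has the following property. Whenever $|\omega_j-\omega|\lesssim s$, the values of $W_j$ on $U$ depend only on $f|_{Y_U}$, up to a negligible error.*

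*Proof.* Insert (8) in (12), and consider a packet $b$ that contributes. By Lemma 3.1, its cell contains a point $X_1=(t_1,P(z_1))$ of a dilate of $U$. Moreover, the angle between $\omega$ and $P'(z_1)$ differs from $\alpha_c$ by $\lessapprox s+\delta$.

The hypothesis of Lemma 3.2 holds. Indeed, either $\delta+s_r\ll\theta$, and then $|c|<1$, or $\theta\lessapprox\delta+s_r$, and then $\theta\lessapprox\delta$ by our choice of $\delta$. So $Y(b)$ is covered by the time-zero slices of the planks $Q_{1,\lambda^{-1/2}}(X_1,e)$, where $e$ is within $\lessapprox s+\delta$ of $\omega$ or of its mirror image in the tangent at $z_1$. Let $Y_U$ be the union of all these slices, and let $Z$ be the set of all the points $z_1$.

*Step 1: the size of $Z$.* On $Z$ we have $|\omega\cdot n|\lessapprox\theta+s$. If $\theta\lessapprox s+\delta$, then $Z$ is covered by $\lessapprox1$ intervals of length $s+\delta$, because the curvature is positive.

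If $s+\delta\ll\theta$, then $|\omega\cdot n|\sim\theta$ on $Z$. The function $P(z)\cdot\omega^\perp$ has derivative $\pm\omega\cdot n$, and it varies by $\lessapprox rs$ on $Z$. So $Z$ lies in $O(1)$ intervals of length $\lessapprox\min(\theta,rs/\theta)$.

By (11), in both cases $Z$ is covered by $\lessapprox\dfrac{rs}{m(s+\delta)}$ intervals $I$ of length $s+\delta$.

*Step 2: one interval.* Fix one of the points, $X_2=(t_2,P(z_2))$, with $z_2\in I$. For any other $X_1$ with $z_1\in I$, put $V=P(z_1)-P(z_2)$. Then
$$|V|\lessapprox\min(r,s+\delta),\qquad|V\cdot\omega^\perp|\lessapprox\min\big(rs,(\theta+s)(s+\delta)\big),$$
$$|t_1-t_2-V\cdot\omega|\lessapprox rs^2.$$
These bounds are unchanged if $\omega$ is replaced by its mirror image in the chord $V$. That chord is parallel to a tangent at a point of $I$. So each direction $e$ attached to $X_1$ is within $\lessapprox s+\delta$ of $\omega$ or of this mirror image. Consequently
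$$|t_1-t_2-V\cdot e|\lessapprox rs^2+(s+\delta)|V\cdot\omega^\perp|+(s+\delta)^2|V|,$$
$$|V\cdot e^\perp|\lessapprox|V\cdot\omega^\perp|+(s+\delta)|V|.$$

Put $h=r^{1/2}s\ge\lambda^{-1/2}$. If $\delta\le2s$, the right sides are $\lessapprox h^2$ and $\lessapprox h$. If $\delta>2s$, then $\delta\sim(\lambda\theta)^{-1/2}$. The right sides are then $\lessapprox h^2+\theta\delta^2\lesssim h^2$ and $\lessapprox\theta\delta\lesssim h$.

In both cases $Q_{1,\lambda^{-1/2}}(X_1,e)\subset Q_{1,h}(X_2,e)$. The directions $e$ range over two arcs of length $\lessapprox s+\delta$. So $\lessapprox(s+\delta)/h$ planks $Q_{1,h}(X_2,e)$ suffice, and each has a time-zero slice of area $\lessapprox h^3$. The interval $I$ therefore contributes an area $\lessapprox(s+\delta)rs^2$.

Multiplying by the number of intervals proves the lemma. ∎

**Lemma 3.5.** *For $t\in J$ and $x\in\mathbb R^2$, $W_j(t,x)$ is negligible for all but $\lessapprox\bar\theta m/(rs_r)$ indices $j$.*

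*Proof.* Suppose that $\omega=\omega_j$ contributes. By (8), (12) and Lemma 3.1, there is a point $(t_1,z_1)$ with
$$r\le t-t_1\le6r,\qquad|x-P(z_1)-(t-t_1)\omega|\lessapprox rs_r\le\bar\theta^2,\qquad|\omega\cdot n(z_1)|\lessapprox\bar\theta.$$
Since $\bar\theta m/r\ge s_r$, it suffices to cover these directions by $\lessapprox1$ arcs of length $\bar\theta m/r$.

If $r\lessapprox\bar\theta$, all the points $P(z_1)$ are within $\lessapprox\bar\theta$ of $x$. So $\omega$ is within $\lessapprox\bar\theta$ of one of two fixed directions, which suffices.

Now let $\bar\theta\ll r$, so that $m=\bar\theta$. Parametrize the boundary by the angle $\varphi$ of its normal, and put $B(\varphi)=(x-P)\cdot n$. Then $B''+B=-R$, where $R>0$ is the radius of curvature. There is a point within $\lessapprox\bar\theta$ of $z_1$ at which the tangent is parallel to $\omega$. At that point $|B|\le\eta$ and $|B'|\ge r/2$, where $\eta=\lambda^{C\varepsilon}\bar\theta^2$ is small.

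The set $\{B\ge-\eta\}$ is an arc: it consists of the normals that separate $x$ from the inner parallel body of $\Theta$ at depth $\eta$. On this arc $B$ is concave. Hence $\{|B|\le\eta,\ |B'|\ge r/2\}$ lies in two arcs of length $O(\eta/r)$, as required. ∎

### 3.4. End of the proof

We use [GWZ, Theorem 1.3] in the following rescaled form.

**Theorem B** (Guth–Wang–Zhang). *Let $V=\sum_jV_j$, where $\hat V_j$ is supported within $O(1/r)$ of the sector of $\{\tau=|\zeta|\sim\lambda\}$ with direction $\omega_j$ and aperture $s_r$. For dyadic $s\in[s_r,1]$, group the $\omega_j$ into arcs $I$ of length $s$. For each $I$, tile $\mathbb R^3$ by planks $U$ of dimensions $r\times rs\times rs^2$ in the direction of $I$. Then*
$$\int_{\mathbb R^3}|V|^4\le C_\varepsilon(\lambda r)^\varepsilon\sum_s\sum_I\sum_U|U|^{-1}\Big(\int_U\sum_{\omega_j\in I}|V_j|^2\Big)^2.$$

Apply this to $V_j=\varrho((t-t_J)/r)W_j$, where $\varrho$ is a Schwartz function with compact spectrum and $\varrho\ge1$ on $[0,1]$. Only planks at time distance $\lessapprox r$ from $J$ matter.

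On such a plank, Lemma 3.4 allows us to replace $f$ by $f1_{Y_U}$. Orthogonality in $j$ and Lemma 3.3 then give
$$\int_U\sum_{\omega_j\in I}|V_j|^2\lessapprox r\,|Y_U|\,\|f\|_\infty^2\lessapprox\frac{|U|}m\,\|f\|_\infty^2.$$
For each $s$, the sum of the left sides over $I$ and $U$ is $\lesssim r\|W(0)\|_2^2$. Summing over $J$ with Lemma 3.3, we obtain
$$\sum_{|J|=r}\int_J\int|W_{J,\theta}|^4\lessapprox\frac rm\,\|f\|_2^2\,\|f\|_\infty^2.\tag{13}$$

Next take $s=s_r$ in Lemma 3.4. The spectrum of $W_j(t)$ has area $\lesssim\lambda^2s_r$. Bernstein's inequality and Lemma 3.3 give, for $t\in J$,
$$|W_j(t,x)|\lessapprox\big(\lambda^2s_r\cdot r^2s_r^3/m\big)^{1/2}\|f\|_\infty=m^{-1/2}\|f\|_\infty.$$
By Lemma 3.5,
$$\|W_{J,\theta}\|_{L^\infty(J\times\mathbb R^2)}\lessapprox\lambda^{1/2}\,\bar\theta\,(m/r)^{1/2}\|f\|_\infty.\tag{14}$$
This gives the first bound in (3). Multiplying (13) by the $2/3$ power of (14) gives
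$$\sum_{|J|=r}\int_J\int|W_{J,\theta}|^{14/3}\lessapprox\lambda^{1/3}\Big(\frac{\bar\theta r}m\Big)^{2/3}\|f\|_2^2\,\|f\|_\infty^{8/3}.$$
Finally, $\bar\theta r/m=\max(\bar\theta,r)\lesssim1$. Summing over $r$ and $\theta$ in (10) proves Proposition 2.1. ∎

## 4. Proof of Theorem 2

After changing $\lambda$ by a constant factor, we may assume that $\chi(1)\ne0$.

### 4.1. A grazing beam in $\mathbb R^2$

Choose coordinates in which $\omega=(1,0)$ is tangent to $\partial\Omega$ at the origin. Put $\theta=M\lambda^{-1/4}$, with $M$ a large constant.

Parametrize the side of the boundary lit from the direction $\omega$ by the grazing angle $\alpha$. Let $P(\alpha)$ be the boundary point and $R(\alpha)$ the radius of curvature. The reflected direction $e(\alpha)$ makes an angle $2\alpha$ with $\omega$. For $\theta<\alpha<2\theta$ and $\ell\ge0$, the points $P(\alpha)-\ell\omega$ form the *beam*, and the points $P(\alpha)+\ell e(\alpha)$ form the *fan*.

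On the fan put $\psi=P(\alpha)\cdot\omega+\ell$. By convexity, $(\psi,\alpha)$ are coordinates there, and the Euclidean metric is
$$d\psi^2+\sigma^2d\alpha^2,\qquad\sigma=\sigma_0+2\ell,\qquad\sigma_0=R\sin\alpha.$$

Take nonzero functions $\varpi\in C_0^\infty(]1,2[)$ and $\beta\in C_0^\infty(]-T/10,T/10[)$. Let $a_0=\varpi(\alpha/\theta)$ on the beam and $a_1=\varpi(\alpha/\theta)(\sigma_0/\sigma)^{1/2}$ on the fan, both extended by zero. Define
$$U(t,x)=B(t-x_1)a_0(x)-B(t-\psi(x))a_1(x),\qquad B(s)=e^{i\lambda s}\beta(s).$$
Then $U=0$ on $\partial\Omega$. The eikonal and transport equations hold exactly, so
$$\square U=-B(t-x_1)\Delta a_0+B(t-\psi)\Delta a_1.$$

The beam has width $\sim\theta^2$, so $|\Delta a_0|\lesssim\theta^{-4}$. On the fan,
$$\Delta=\sigma^{-1}\partial_\psi\sigma\partial_\psi+\sigma^{-1}\partial_\alpha\sigma^{-1}\partial_\alpha,$$
where $\sigma\gtrsim\theta$ has bounded derivatives. Hence $|\Delta a_1|\lesssim\theta^{-4}(\theta/\sigma)^{1/2}$. For $|t|\le T$ it follows that
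$$\|U(t)\|_2\lesssim\theta,\qquad\|\square U(t)\|_2\lesssim M^{-4}\lambda\theta.$$

We deduce that $\|(H^2-\lambda^2)U\|_2\lesssim\lambda\theta$, and hence $\|(H-\lambda)U\|_2\lesssim\theta$. So $V=(H-i\partial_t)U$ equals $2\lambda U+O_{L^2}(\theta)$. It also satisfies $(\partial_t-iH)V=-i\square U$. Duhamel's formula shows that, for $f=\overline{U(T/2)}$ and $0\le t\le T$,
$$\big\|\chi(H/\lambda)e^{itH}f-\chi(1)\overline{U(T/2-t)}\big\|_2\lesssim(M^{-4}+\lambda^{-1})\,\theta.$$

The function $f$ has size $O(\theta^{1/2})$ and is supported in a part of the fan of area $O(\theta)$. So $\|f\|_p\lesssim\theta^{1/2+1/p}$.

For $4T/5\le t\le T$, the function $U(T/2-t)$ has norm $\sim\theta$ and is supported in a part of the beam of area $O(\theta^2)$. If $M$ is large, Hölder's inequality on that set gives $\|\chi(H/\lambda)e^{itH}f\|_p\gtrsim\theta^{2/p}$.

The ratio of the two norms is $\gtrsim\theta^{-(1/2-1/p)}\sim\lambda^{\frac14(\frac12-\frac1p)}$, as claimed.

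### 4.2. Compression by a mirror in $\mathbb R^d$, $d\ge3$

Let $k=1$ in the first case of Theorem 2, and $k=\lfloor\frac{d-1}2\rfloor$ in the second. We first find an open set of points whose rays are all reflected into one affine subspace of codimension $k$.

Let $L$ be a linear subspace of codimension $k$, and let $q_0\in\partial\Omega$. Take $q\in(q_0+L)\cap\partial\Omega$, a unit vector $\omega\in L$ with $\omega\cdot n(q)>0$, and $\ell>0$. Put
$$y=q-\ell\omega^*,\qquad\omega^*=\omega-2(\omega\cdot n)n.$$
The ray leaving $y$ in the direction $\omega^*$ is reflected transversally at time $\ell$ and then stays in $q_0+L$.

We claim that $L$ can be chosen so that $(q,\omega,\ell)\mapsto y$ is a submersion at some point with $\ell=T/3$. The variations of $\omega$ and $\ell$ span the mirror image $L^*$ of $L$, whose orthogonal complement is $\{\nu^*:\nu\perp L\}$. Let $\mathcal S=dn$ be the shape operator, and put $L_0=L\cap T_{q_0}\partial\Omega$. A variation $q'\in L_0$ produces a variation $y'$ with
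$$y'\cdot\nu^*=-2\ell\,\mathcal Sq'\cdot z_\nu,\qquad z_\nu=(n\cdot\nu)\omega-(\omega\cdot n)\nu\in T_{q_0}\partial\Omega.$$
So we need that $\mathcal Sz_\nu$ is not orthogonal to $L_0$, for every nonzero $\nu\perp L$.

- For $k=1$, choose $\nu$ neither parallel nor orthogonal to $n(q_0)$. Then $\omega\mapsto z_\nu$ is an isomorphism from $L$ onto the tangent space. Since $\mathcal S$ is invertible and $L_0\ne\{0\}$, a generic $\omega$ works.
- In the second case, let $e_1,\dots,e_{d-1}$ be principal directions with distinct curvatures. Take $L^\perp=\operatorname{span}\{e_{2i-1}+e_{2i}:i\le k\}$ and $\omega=n(q_0)$. Then $z_\nu=-\nu$. For $\nu\ne0$, the vector $\mathcal S\nu$ pairs nontrivially with one of the vectors $e_{2i-1}-e_{2i}\in L_0$.

This proves the claim. A local section of the submersion gives a small ball of points $y$, each with a direction $e_y$. The corresponding rays are reflected transversally before time $T/2$ and then remain in $q_0+L$.

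Let $y$ run over a maximal $\lambda^{-1/2}$-separated subset of this ball. Put
$$f_y(x)=e^{-i\lambda e_y\cdot(x-y)-\lambda|x-y|^2/2},$$
multiplied by a fixed cutoff supported away from $\Theta$ and equal to $1$ near the ball. We use the construction of Gaussian beams with transversal reflection [R]. It shows that, uniformly in $y$ and in $t\in[3T/4,T]$, the function $\chi(H/\lambda)e^{itH}f_y$ has squared $L^2$ norm $\gtrsim\lambda^{-d/2}$ within distance $C\lambda^{-1/2}$ of the point reached by the ray.

All these neighbourhoods lie in one set $\Sigma$ of volume $O(\lambda^{-k/2})$, namely a bounded part of the $C\lambda^{-1/2}$-neighbourhood of $q_0+L$. There are $\sim\lambda^{d/2}$ points $y$. Averaging over signs, we find $f=\sum_y\pm f_y$ such that
$$\|f\|_p\lesssim1,\qquad\|\chi(H/\lambda)e^{itH}f\|_{L^2([3T/4,T]\times\Sigma)}\gtrsim1.$$
By Hölder's inequality, the left side of (1) is $\gtrsim\lambda^{\frac k2(\frac12-\frac1p)}$. This proves Theorem 2, and completes the proof of Theorem 1. ∎
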